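\documentclass[12pt]{article}
\usepackage{amssymb,amsthm,amsmath}

\theoremstyle{plain}
\newtheorem{Proposition}{Proposition}
\newtheorem{Theorem}{Theorem}
\newtheorem{THEOREM}{Theorem}
\renewcommand{\theTHEOREM}{\roman{THEOREM}}
\newtheorem{Corollary}{Corollary}
\newtheorem{Definition}{Definition}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand\wt{\widetilde}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Osc}{Osc}
\def\la{\lambda}
\def\La{\Lambda}
\def\L{{\mathcal L}}
\def\cH{{\mathcal H}}
\def\bH{{\mathbb H}}
\def\R{{\mathfrak R}}
\def\y{{\mathbf y}}
\def\bs{{\mathbf s}}
\def\bj{{\mathbf j}}
\def\one{{\mathbf 1}}

\begin{document}

{\bf UDC 517.984.52}

\begin{center}
{\Large\bf Almost everywhere convergence of spectral decompositions for Sturm--Liouville and Dirac operators:
the exact Weyl multiplier}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
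\end{center}

\medskip

Let $X=(a,b)$ be a finite or infinite interval. We study the Sturm--Liouville and Dirac expressions
\begin{gather}
\ell(y)=\rho^{-1}\bigl(-(py')'+qy\bigr),\label{eq:SL}\\
\ell(\y)=\rho^{-1}\bigl(B\y'+P\y\bigr),\qquad B=\begin{pmatrix}0&-1\\1&0\end{pmatrix}.\label{eq:D}
\end{gather}
In \eqref{eq:SL} the functions $1/p$, $q$, $\rho$ are real and locally summable, and $p,\rho>0$ almost everywhere. In
\eqref{eq:D} the $2\times2$ matrices $P$, $\rho$ are real, symmetric and locally summable, and $\rho>0$ almost
everywhere. By $\L$ we denote any self-adjoint realization of either expression in $\bH=L_2(X;\rho)$ with separated
boundary conditions (no condition is imposed at a limit point endpoint). Its spectral measure is $E(\cdot)$, and
$E_\la=E((-\infty,\la])$. If the spectrum is discrete, the normalized eigenfunctions $y_i$ are numbered by consecutive
integers in increasing order of the eigenvalues. The model example is the string
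\begin{equation}\label{eq:string}
-y''=\la\rho y,\qquad y(0)=y(\pi)=0,\qquad 1/2\le\rho\le2 .
\end{equation}
For it we write $c_i(f)=\int_0^\pi fy_i\rho\,dx$ and $S^\rho_if=c_1(f)y_1+\dots+c_i(f)y_i$.

The standard way to prove that an eigenfunction expansion converges pointwise is to show that it is equiconvergent with
a trigonometric series. For classical coefficients this was done by A.~Haar, V.~A.~Steklov, Ya.~D.~Tamarkin and M.~Stone;
see the survey \cite{Min}. Much later work has been devoted to lowering the regularity of the coefficients.
Sturm--Liouville operators with distribution potentials were treated by V.~A.~Vinokurov and V.~A.~Sadovnichii
\cite{VinSad} and by I.~V.~Sadovnichaya \cite{Sad10}. Dirac operators were treated by P.~Djakov and B.~Mityagin
\cite{DM} and, for potentials in $L_\varkappa$ with $\varkappa>1$, by I.~V.~Sadovnichaya \cite{Sad15}. A systematic account
is given by A.~M.~Savchuk and I.~V.~Sadovnichaya in \cite{SavSad}. Wherever uniform equiconvergence holds for all
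$f\in L_2$, Carleson's theorem passes to the eigenfunction expansion.

For rougher coefficients the eigenfunctions need not resemble sines. C.~Castro and E.~Zuazua \cite{CZ} showed that they
can concentrate near a point even when the density of the string is H\"older continuous of every order less than one.
To our knowledge, the only general result on almost everywhere convergence in this situation has been the
Menshov--Rademacher theorem, which uses nothing but orthogonality (see \cite{CDY} for versions for self-adjoint operators),
and it has not been known whether Carleson's theorem remains true. This question differs from the one studied in
\cite{DenM}, \cite{Den}, where the spectral parameter is fixed and the limit is taken in the space variable.

\begin{Definition}
A sequence $W(i)\ge0$ is a {\it Weyl multiplier} for an orthonormal system $\{y_i\}$ if the condition
$\sum|c_i|^2W(|i|)<\infty$ implies that $\sum c_iy_i$ converges almost everywhere.
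\end{Definition}

In this paper we find the exact Weyl multiplier for the class of all operators $\L$. It is
$$
\Omega(i)=\Bigl(\frac{\ln i}{\ln\ln i}\Bigr)^2\qquad(\text{we put }\Omega(i)=\Omega(16)\text{ for }i<16).
$$
This sequence suffices with no further assumption on the coefficients (Theorem~\ref{tm:upper}). No sequence
$o(\Omega(i))$ suffices, even for continuous functions and strings whose density is H\"older continuous of every order
less than one (Theorem~\ref{tm:lower}). In particular, Carleson's theorem fails for regular Sturm--Liouville problems.
Among moduli of continuity of the density, the Lipschitz one is the exact limit of its validity
(Corollary~\ref{cor:lip}). The following three results are known.

\begin{THEOREM}[Menshov, Rademacher; see \cite{KS}]
The sequence $\ln^2(i+2)$ is a Weyl multiplier for every orthonormal system. No nondecreasing sequence $o(\ln^2i)$ has
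this property.
\end{THEOREM}

\begin{THEOREM}[\cite{Car}]\label{tm:Car}
The trigonometric Fourier series of a function in $L_2$ converges almost everywhere.
\end{THEOREM}

\begin{THEOREM}[\cite{Sad15}]\label{tm:Sad}
Consider the operator $\diag(-i,i)\y'+P\y$ on $[0,\pi]$ with Birkhoff regular boundary conditions and an off-diagonal
potential $P\in L_\varkappa$, $\varkappa>1$. Let $S_m$ be the partial sum of the spectral decomposition over the indices
$-2m,\dots,2m+1$, and let $S_m^0$ be the same sum for $P=0$. If $1/\varkappa+1/\mu-1/\nu\le1$ and
$(\varkappa,\mu,\nu)\ne(\infty,1,\infty)$, then $\|S_mf-S_m^0f\|_{L_\nu}\to0$ for every $f\in L_\mu$.
\end{THEOREM}

We first prepare the upper estimate. In Propositions \ref{st:local} and \ref{st:square} and in Theorem \ref{tm:upper} we
identify $\bH$ with an unweighted $L_2$ space through multiplication by $\rho^{1/2}$, and $C$ denotes absolute
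constants. We write $\|\cdot\|_U$ for the norm in $L_2(U)$ and $\|\cdot\|_{HS}$ for the Hilbert--Schmidt norm. Apart from
self-adjointness, we use only the form of the resolvent $\R(z)=(\L-z)^{-1}$ (see \cite{Wei}):
\begin{equation}\label{eq:Green}
\R(z)f(x)=\psi_+(x)\int_a^x\psi_-^{\top}f+\psi_-(x)\int_x^b\psi_+^{\top}f,\qquad z=c+it,\quad t>0.
\end{equation}
Here $\psi_\pm$ are the suitably normalized Weyl solutions. The functions $a_-(x)=\int_a^x|\psi_-|^2$ and
$a_+(x)=\int_x^b|\psi_+|^2$ are finite and positive on $X$.

By \eqref{eq:Green}, the measure $U\mapsto t^2\|\one_U\R(z)\|^2_{HS}$ has the locally summable density
\begin{equation}\label{eq:dens}
t^2\bigl(a_-|\psi_+|^2+a_+|\psi_-|^2\bigr)=t^2a_-a_+\cdot\bigl(\ln(a_-/a_+)\bigr)'.
\end{equation}
Let $\tau_z(x)$ be a primitive of this density, and fix an integer $\kappa\ge2$. We call the intervals
$D_j=\{x:\lfloor\tau_z(x)\rfloor=j\}$ the {\it blocks} of $z$, and the level sets of $\lfloor\kappa\tau_z(x)\rfloor$ the
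{\it cells} of $z$. Each block consists of at most $\kappa$ cells. Fix also a smooth function $\chi$ with
$0\le\chi\le1$, equal to $1$ on $[-2,2]$ and to $0$ outside $(-3,3)$, and put $\chi_{c,t}(s)=\chi((s-c)/t)$.

\begin{Proposition}\label{st:local}
Let $z=c+it$, $t>0$.

{\rm(a)} For every $t'\ge t$ and every integer $w\ge1$ there is an operator $A$ such that
$\|A-\chi_{c,t'}(\L)\|\le C/w$ and $\one_{D_j}A\one_{D_l}=0$ for $|j-l|>w$.

{\rm(b)} Every cell $I$ of $z$ carries a measure $d_I$ of total mass at most $2$ with the following property. If
$d_I(U)\le1/\kappa$ and $u$ is in the domain of $\L$, then
$$
\|u\|_{U\cap I}\le\kappa^{-1/2}\bigl(\|u\|_I+2t^{-1}\|(\L-z)u\|_I\bigr).
$$
\end{Proposition}

\begin{proof}
(a) For $x\le x'$ the operators $\one_{(x',b)}\R(z)\one_{(a,x)}$ and $\one_{(a,x)}\R(z)\one_{(x',b)}$ have rank one and
norm $(a_-(x)a_+(x'))^{1/2}$. Taking $x=x'$ gives $t^2a_-a_+\le1$. Hence, by \eqref{eq:dens},
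\begin{equation}\label{eq:decay}
t^2a_-(x)a_+(x')\le\Bigl(\frac{a_-(x)a_+(x')}{a_-(x')a_+(x)}\Bigr)^{1/2}\le e^{-(\tau_z(x')-\tau_z(x))/2}.
\end{equation}
Put $z'=c+it'$. Since $t/|s-z|\le t'/|s-z'|$ for real $s$, we have $d\tau_z\le d\tau_{z'}$. Consider the unitary
operator $V=1+2it'\R(z')$ as a block matrix with respect to $\{D_j\}$. By \eqref{eq:decay} applied at $z'$, its $k$-th
diagonal has norm at most $2e^{-(|k|-1)/4}$. Conjugation by $U_\theta=\exp(i\theta\lfloor\tau_z\rfloor)$ multiplies this
diagonal by $e^{ik\theta}$, so $\|U_\theta VU_\theta^{-1}-V\|\le C|\theta|$.

Next, $\chi_{c,t'}(\L)=\sum_{k\in\mathbb Z}\gamma_kV^k$, where $\gamma_k$ are the Fourier coefficients of a fixed smooth
function on the circle. As $\sum|k\gamma_k|<\infty$, we get
$\|U_\theta\chi_{c,t'}(\L)U_\theta^{-1}-\chi_{c,t'}(\L)\|\le C|\theta|$. Let $J_w$ be the Jackson kernel: a nonnegative
trigonometric polynomial of degree at most $w$ with $\int_{-\pi}^\pi J_w=1$ and $\int_{-\pi}^\pi|\theta|J_w\le C/w$. The
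operator $A=\int_{-\pi}^\pi J_w(\theta)U_\theta\chi_{c,t'}(\L)U_\theta^{-1}d\theta$ has both required properties.

(b) Let $\Pi_I$ be the orthogonal projection in $L_2(I)$ onto the linear combinations of $\psi_-,\psi_+$ that belong to
$L_2(I)$. Put $d_I(U)=\|\one_U\Pi_I\|_{HS}^2$ and $v=t^{-1}(\L-z)u$. By \eqref{eq:Green}, on $I$ we have $u=u_0+u_1$, where
$\Pi_Iu_0=u_0$ and $u_1=t\R(z)\one_Iv$. The definition of a cell gives $\|u_1\|_I\le\kappa^{-1/2}\|v\|_I$. Finally,
$\|u_0\|_{U\cap I}\le d_I(U)^{1/2}\|u_0\|_I\le\kappa^{-1/2}(\|u\|_I+\|v\|_I)$.
\end{proof}

For a bounded interval $H$ of the spectral axis, let $c_H$ be its centre, $r_H$ half its length, and $z_H=c_H+ir_H$.
Orthogonality alone gives the next inequality with $n$ in place of $n^{11/12}$. The gain comes from sorting points by
density, a device that goes back to C.~Fefferman's proof \cite{Fef} of Theorem~\ref{tm:Car}.

\begin{Proposition}\label{st:square}
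Let $n=\kappa^{12}$, and let $\cH_0=\{H_0\},\cH_1,\dots,\cH_n$ be finite partitions of a bounded interval $H_0$ into
intervals of positive length. Suppose that each $H\in\cH_k$, $k\ge1$, lies in an interval $H^*\in\cH_{k-1}$ with
$r_H\le r_{H^*}/2$. Let $\la:X\to H_0$ be measurable, and put
$$
X(H)=\{x:\la(x)\in H\},\qquad \sigma_H=\{s\in H^*:|s-c_H|\ge3r_H\}.
$$
Then for every $g\in\bH$
\begin{equation}\label{eq:square}
\sum_{k=1}^n\sum_{H\in\cH_k}\|E(\sigma_H)\one_{X(H)}g\|^2\le Cn^{11/12}\|g\|^2.
\end{equation}
\end{Proposition}

\begin{proof}
Let $H_k(x)$ be the interval of $\cH_k$ containing $\la(x)$. Put $l=\kappa^6$ and divide the levels $1,\dots,n$ into $l$
groups, the $j$-th being $(j-1)l<k\le jl$. Let $k$ belong to the $j$-th group, and let $I$ be the cell of $z_{H_k(x)}$
containing $x$. We call $x$ {\it light at level} $k$ if
$$
d_I\bigl(X(H_{jl}(x))\bigr)\le1/\kappa .
$$
Let $\beta(x)$ be the number of the first group containing a level at which $x$ is light, with $\beta(x)=\infty$ if there
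is none. At the levels of the $j$-th group write $g=g\one_{\beta=j}+g\one_{\beta<j}+g\one_{\beta>j}$. We estimate the three
contributions to \eqref{eq:square} separately.

1) The terms with $\beta=j$ contribute at most $\sum_jl\|g\one_{\beta=j}\|^2\le\kappa^6\|g\|^2$.

2) Fix $k$ in the $j$-th group and $H\in\cH_k$, and put $U=X(H)\cap\{\beta<j\}$. Every $x\in U$ is light at some level
$k'$ of a group $j'<j$. Put $H'=H_{k'}(x)$. Then $H'\supset H^*$ and $H_{j'l}(x)\supset H$, so $x$ lies in a cell $I$ of
$z_{H'}$ with $d_I(X(H))\le1/\kappa$.

Let $u=E(H^*)u$ and $v=r_{H^*}^{-1}(\L-c_{H^*})u$. Then $\|v\|\le\|u\|$, and
$r_{H'}^{-1}|(\L-z_{H'})u|\le|v|+2|u|$ pointwise. For each of the cells just found, Proposition \ref{st:local}(b) therefore gives
$$
\|u\|_{U\cap I}^2\le C\kappa^{-1}\bigl(\|u\|_I^2+\|v\|_I^2\bigr).
$$
A compact subinterval of $X$ meets only finitely many of these cells. Any finite family of intervals has a subfamily
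with the same union that covers no point more than twice. Hence $\|u\|_U^2\le C\kappa^{-1}\|u\|^2$, that is,
$\|E(H^*)\one_U\|^2\le C/\kappa$. Since $\sigma_H\subset H^*$, the terms with $\beta<j$ contribute at most
$Cn\kappa^{-1}\|g\|^2=C\kappa^{11}\|g\|^2$.

3) Put $\Delta_H=\chi_{c_H,r_{H^*}}-\chi_{c_H,r_H}$. Then $|\Delta_H|\le1$, and $\Delta_H=1$ on $\sigma_H$. If $s_0\in H$
and $\Delta_H(s)\ne0$, then $r_H<|s-s_0|<4r_{H^*}$. The radii decrease at least by half at each level, so for all $s$
and $s_0$
\begin{equation}\label{eq:chain}
\sum_{k=1}^n\ \sum_{H\in\cH_k,\ H\ni s_0}\Delta_H(s)^2\le3 .
\end{equation}
For $T\in\cH_{jl}$ put $g_T=g\one_{\beta>j}\one_{X(T)}$. Fix $k$ in the $j$-th group and $H\in\cH_k$. If $T\subset H$ and
$g_T$ does not vanish on a cell $I$ of $z_H$, then $d_I(X(T))>1/\kappa$. The sets $X(T)$ are disjoint. So there are at most
$2\kappa$ such $T$ for each cell, and at most $2\kappa^2$ for each block.

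Proposition \ref{st:local}(a) with $w=\kappa^3$ gives an operator $A$ with $\|A-\Delta_H(\L)\|\le C\kappa^{-3}$ such that
at most $2\kappa^2(2w+1)\le6\kappa^5$ of the functions $Ag_T$, $T\subset H$, are nonzero at any one point. Consequently
\begin{align*}
\Bigl\|E(\sigma_H)\sum_{T\subset H}g_T\Bigr\|^2\le\Bigl\|\Delta_H(\L)\sum_{T\subset H}g_T\Bigr\|^2
&\le C\sum_{T\subset H}\bigl(\kappa^5\|Ag_T\|^2+\kappa^{-6}\|g_T\|^2\bigr)\\
&\le C\kappa^5\sum_{T\subset H}\bigl(\|\Delta_H(\L)g_T\|^2+\kappa^{-6}\|g_T\|^2\bigr).
\end{align*}
The functions $g_T$ are the same at all $\kappa^6$ levels of the group. Summing over these levels and over $H$, and
using \eqref{eq:chain} with $s_0\in T$, we obtain at most $C\kappa^5\|g\|^2$. All groups together contribute at most
$C\kappa^{11}\|g\|^2$.
\end{proof}

We turn to the lower estimate and start with a finite-dimensional model. In Propositions \ref{st:matrix} and
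\ref{st:step}, $n$ is any large integer, $o(1)$ refers to $n\to\infty$, and
$$
m=n^5,\qquad K=2m+2,\qquad N=K^n,\qquad\text{so that}\quad n\asymp\ln N/\ln\ln N .
$$
We construct a Jacobi matrix whose matrix of eigenvectors is almost the $n$-th tensor power of an orthogonal matrix $O$.
The latter is a discrete form of the unitary operator ``identity minus Hardy averaging'' \cite{BHS}. The tensor
structure is produced by iterating a polynomial, as in the theory of orthogonal polynomials on Julia sets \cite{BGH},
\cite{BBM}.

\begin{Proposition}\label{st:matrix}
For all large $n$ there exist a real symmetric $N\times N$ matrix $\Gamma$, a unit vector $F\in\mathbb R^N$ and a set $G$
of indices with the following properties.

{\rm(a)} $\Gamma_{st}=\alpha_s\beta_t$ for $s\le t$, where $|\alpha_s|,|\beta_s|\le e^{N^3}$.

{\rm(b)} The eigenvalues of $\Gamma$ are simple, lie in $(1/2,1)$, and are at least $e^{-N^2}$ apart.

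{\rm(c)} $\sum_{s\in G}F_s^2=1-o(1)$. For $s\in G$ we have $F_s^2\ge1/N$ and
$\max_\gamma|(\Pi_\gamma F)_s|\ge n|F_s|/2$. Here $\gamma$ runs over the eigenvalues of $\Gamma$, and $\Pi_\gamma$ is the
spectral projection of $\Gamma$ for $(\gamma,\infty)$.
\end{Proposition}

\begin{proof}
Put $\mu=1-n^{-2}$, $\delta=e^{-N}$, $\eta=\delta^{4K^3}$. Define $K$ points and $K$ weights by
\begin{gather*}
\xi_j=\delta^j,\qquad \xi_{m+1+j}=2\delta^j\qquad(1\le j\le m+1),\\
w_j=(1-\mu^2)\mu^{2j-2}\ \ (j\le m),\qquad w_{m+1}=\mu^{2m},\qquad w_j=\delta^{4K^2j}\ \ (j>m+1).
\end{gather*}
Let $O=(O_{sj})$, $0\le s<K$, $1\le j\le K$, be the matrix whose nonzero entries are
\begin{gather*}
O_{0j}=\sqrt{w_j}\quad(j\le m+1),\qquad O_{s,s+1}=1\quad(s>m),\\
O_{ss}=\mu,\qquad O_{sj}=-\sqrt{1-\mu^2}\,\mu^{-s}\sqrt{w_j}\qquad(1\le s\le m,\ s<j\le m+1).
\end{gather*}
Since $w_{s+1}+\dots+w_{m+1}=\mu^{2s}$, each row with $1\le s\le m$ is a unit vector orthogonal to row $0$. On its
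support all the preceding rows are proportional to row $0$. Thus $O$ is orthogonal. For $1\le s\le m-n^3$ the sum
$b_s=\sum_{s<j\le m}O_{sj}=-(1+\mu)(1-\mu^{m-s})$ satisfies
\begin{equation}\label{eq:rows}
b_s=-2+o(1),\qquad |\mu+b_s+1|\le2e^{-n}.
\end{equation}

{\it Polynomials approximating the rows of $O$.} Put $r_s(\la)=\prod_{i=1}^s(1-\la/\xi_i)$, $h_0=1$, and
$$
h_s=\frac{\mu(r_{s-1}-r_s)}{\sqrt{w_s}}-\frac{\sqrt{1-\mu^2}}{\mu^{s}}\,r_s\quad(1\le s\le m),\qquad
h_s=\frac{r_s}{\sqrt{w_{s+1}}\,r_s(\xi_{s+1})}\quad(m<s<K).
$$
Then $\deg h_s=s$. We have $r_s(\xi_j)=0$ for $j\le s$, and $|r_s(\xi_j)-1|\le2\delta$ for $s<j\le m+1$. For all $j>s$ we
have $2^{-K}\le|r_s(\xi_j)|\le\delta^{-K^2}$. Moreover, $\mu^{-m}\le e^{2n^3}$, and $|h_s'|\le\delta^{-3K^3}$ on $[0,1]$.
These bounds and the choice of the weights give, for all $s$ and $j$,
\begin{equation}\label{eq:approx}
|\sqrt{w_j}\,h_s(\la)-O_{sj}|\le\delta^{1/2}\qquad\text{for }\la\in U_j:=[\xi_j-\eta,\xi_j+\eta].
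\end{equation}

{\it Iteration.} Let $T(\la)=\eta^{-2}\prod_{j=1}^K(\la-\xi_j)$, and let $T^k$ denote its $k$-th iterate. The points
$\xi_j$ are at least $\delta^K$ apart. So $\eta^{-1}\le|T'|\le\eta^{-2}$ on $U_j$, and $T(U_j)\supset[-1,1]$. For
$j\le m+1$ there are exactly $2j-1$ zeros of $T$ to the right of $\xi_j$, and therefore $T$ decreases on $U_j$.

For $\bj=(j_1,\dots,j_n)\in\{1,\dots,K\}^n$ let $\la_\bj$ be the unique point with $T^{k-1}(\la_\bj)\in U_{j_k}$ for
$k=1,\dots,n$ and $T^n(\la_\bj)=0$. These $N$ points lie in $(0,1)$ and are at least $\eta^{2n}$ apart. Suppose that two
words $\bj,\bs\in\{1,\dots,m\}^n$ first differ at the $k$-th place. Each of the preceding $k-1$ applications of $T$
reverses the order, and $\xi_1>\dots>\xi_m$. Hence
\begin{equation}\label{eq:order}
\la_\bj<\la_\bs\iff\text{$k$ is odd and $j_k>s_k$, or $k$ is even and $j_k<s_k$.}
\end{equation}

Place the mass $w_\bj=w_{j_1}\cdots w_{j_n}$ at $\la_\bj$. The polynomials $h_\bs=\prod_{k=1}^nh_{s_k}\circ T^{k-1}$,
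$\bs\in\{0,\dots,K-1\}^n$, have degrees $\sum s_kK^{k-1}$. These take each value $0,\dots,N-1$ once, and we number the
$\bs$ from $1$ to $N$ in order of degree. By \eqref{eq:approx}, the matrix $(\sqrt{w_\bj}\,h_\bs(\la_\bj))$ differs from the
orthogonal matrix $O^{\otimes n}$ by at most $\epsilon=2nN\delta^{1/2}$ in norm. The projection of any of its rows onto
the span of the others then has norm at most $C\epsilon$. So Gram--Schmidt orthonormalization moves each row by at most
$C\epsilon$ and yields an orthogonal matrix $Q$ with $\|Q-O^{\otimes n}\|\le\delta^{1/3}$.

The rows of $Q$ correspond to the orthonormal polynomials of our measure. Therefore $J=Q\diag(\la_\bj)Q^\top$ is a Jacobi
matrix. Put $\Gamma=(1+J)^{-1}$. Property (b) holds because $\eta^{2n}/4\ge e^{-N^2}$.

{\it Property} (a). The inverse of a Jacobi matrix satisfies $\Gamma_{st}=\Gamma_{sN}\Gamma_{1t}/\Gamma_{1N}$ for
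$s\le t$. So it suffices to show that $|\Gamma_{1N}|\ge e^{-N^3}$. The number $|\Gamma_{1N}|\det(1+J)$ is the modulus of
the product of the entries $J_{s,s+1}$. This equals the norm of the monic orthogonal polynomial of degree $N-1$
divided by the norm of $1$. By Lagrange's formula, a monic polynomial of that degree has modulus at least
$\eta^{2nN}/N$ at one of the points $\la_\bj$. Also $w_\bj\ge\eta^n$, $\sum w_\bj\le2$ and $\det(1+J)\le2^N$. Thus
$|\Gamma_{1N}|\ge\eta^{3nN}\ge e^{-N^3}$.

{\it Property} (c). Let $c_\bj=m^{-n/2}$ for $\bj\in\{1,\dots,m\}^n$ and $c_\bj=0$ otherwise. Put $F=Qc$ and
$G=\{1,\dots,m-n^3\}^n$. For $\bs\in G$, \eqref{eq:rows} gives
$$
m^{n/2}F_\bs=\prod_{k=1}^n(\mu+b_{s_k})+o(1)=(-1)^n+o(1).
$$
This proves the first two assertions of (c), since $G$ has $(1-n^{-2})^nm^n$ elements. Take $\gamma=(1+\la_\bs)^{-1}$.
Then $(\Pi_\gamma F)_\bs=\sum_{\la_\bj<\la_\bs}Q_{\bs\bj}c_\bj$. Replace $Q$ by $O^{\otimes n}$ and group the terms by the
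first place $k$ at which $\bj$ differs from $\bs$. By \eqref{eq:order}, even $k$ contribute nothing, because $O_{sj}=0$
for $j<s$. We obtain
$$
m^{n/2}(\Pi_\gamma F)_\bs=\sum_{k\ \mathrm{odd}}\mu^{k-1}b_{s_k}\prod_{i>k}(\mu+b_{s_i})+o(1)=(-1)^nn\,(1+o(1)).\qedhere
$$
\end{proof}

The next proposition inserts the matrix $\Gamma$ into the spectrum of a given string, near a large number $\La^2$.
Resonant oscillations of a coefficient have been used to make a solution grow and decay since the work of J.~von Neumann
and E.~Wigner \cite{NW}, and they also underlie \cite{CZ}. The gaps in the spectrum of $\Gamma$ are extremely small, so
we prescribe a pair of solutions exactly and recover the density from them. Put
$$
\Osc_\La(\rho,f)(x)=\max_{\La/2\le i\le i'\le2\La}|S^\rho_{i'}f(x)-S^\rho_if(x)|.
$$

\begin{Proposition}\label{st:step}
Let $\rho\in C^\infty[0,\pi]$, $1/2<\rho<2$, and $\varepsilon>0$. There is a constant $C=C(\rho,\varepsilon)$ such that
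the following holds for all large $n$ and all $\La\ge N^{20}$ with $\La\int_0^\pi\sqrt\rho\in\pi/2+\pi\mathbb Z$. There
exist $\wt\rho\in C^\infty[0,\pi]$ with $1/2<\wt\rho<2$ and $f\in C_0^\infty(0,\pi)$ such that
$$
|\wt\rho-\rho|\le N^{17}/\La,\qquad|\wt\rho\,'-\rho'|\le N^{17},\qquad|f|\le C/n,\qquad|f'|\le C\La/n,
$$
and $\Osc_\La(\wt\rho,f)\ge1$ outside a set of measure at most $\varepsilon$.
\end{Proposition}

\begin{proof}
Implied constants depend only on $\rho$. Write $[u,v]=u_1v_2-u_2v_1$ and $\vartheta(x)=\int_0^x\sqrt\rho$. By the
Liouville--Green asymptotics and the condition on $\La$, the equation $Y''=-\La^2\rho Y$ has a solution with values in
$\mathbb R^2$ such that $Y_1(0)=Y_2(\pi)=0$, $[Y',Y]=1$, and
\begin{equation}\label{eq:WKB}
\La^{1/2}Y=\rho^{-1/4}(\sin\La\vartheta,\ \cos\La\vartheta)^\top+O(\La^{-1}),\qquad Y^{(k)}=O(\La^{k-1/2}),\quad 0\le k\le3 .
\end{equation}

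Take $\Gamma$, $F$, $G$ from Proposition \ref{st:matrix}. Put $v_s=(\alpha_s,\beta_s)^\top$ and $e_s=v_s/|v_s|$. Here
$|v_s|\ge1$, since $\alpha_s\beta_s=\Gamma_{ss}>1/2$. Divide $[0,\pi]$ into consecutive intervals $I_1,\dots,I_N$ of
lengths
$$
|I_s|=\pi(F_s^2+N^{-2})/(1+N^{-1}).
$$
Choose smooth functions $\zeta_s$, $0\le\zeta_s\le1$, supported inside $I_s$, equal to $1$ on a subinterval of length
$(1-1/N)|I_s|$, and such that $\zeta_s^{(k)}=O(N^{3k})$ for $k\le4$. The numbers $\theta_s\in[0,2N^4]$ will be chosen below.
For $x\in I_s$ let $Z(x)$ be the matrix that multiplies $e_s$ by $e^{\theta_s\zeta_s(x)}$ and the orthogonal direction by
$e^{-\theta_s\zeta_s(x)}$. Then $Z$ is smooth, $\det Z=1$, and $Z$ is the identity near $0$ and $\pi$. The matrix
$M=Z^{-1}Z'$ and its first three derivatives are $O(N^{16})$.

{\it The new density.} Put
$$
\nu=1+[MY,Y],\qquad \widehat Y=\nu^{-1/2}Y,\qquad \wt Y=Z\widehat Y,\qquad D=\frac d{dx}+M.
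$$
By \eqref{eq:WKB}, $(\nu-1)^{(k)}=O(N^{16}\La^{k-1})$ for $0\le k\le3$. In particular $\nu$ is close to $1$, and
\begin{equation}\label{eq:DY}
D^k\widehat Y-Y^{(k)}=O(N^{16}\La^{k-3/2}),\qquad 0\le k\le3 .
\end{equation}
We have $\wt Y^{(k)}=ZD^k\widehat Y$, and $Z$ preserves the bracket. Hence $[\wt Y',\wt Y]=\nu^{-1}[Y'+MY,Y]=1$.
Differentiating this identity shows that $\wt Y''$ is parallel to $\wt Y$. Thus $\wt Y''=-\La^2\wt\rho\,\wt Y$ for a
smooth function $\wt\rho$, and
$$
\La^2\wt\rho=[D^2\widehat Y,D\widehat Y],\qquad\La^2\wt\rho\,'=[D^3\widehat Y,D\widehat Y].
$$
Likewise $\La^2\rho=[Y'',Y']$ and $\La^2\rho'=[Y''',Y']$. By \eqref{eq:DY}, $\wt\rho-\rho=O(N^{16}/\La)$ and
$\wt\rho\,'-\rho'=O(N^{16})$. This proves the assertions about $\wt\rho$, whatever the numbers $\theta_s$ are.

{\it Choice of $\theta_s$.} On $I_s$ we have
$$
\wt Y=u_se_s+O(\La^{-1/2}),\qquad u_s=\nu^{-1/2}(e^{\theta_s\zeta_s}-1)\,e_s^\top Y .
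$$
By \eqref{eq:WKB}, $\La^{1/2}e_s^\top Y=\rho^{-1/4}\sin(\La\vartheta+\mathrm{const})+O(\La^{-1})$. As $\La|I_s|\ge N^{18}$,
the norm of $u_s$ in $L_2(\wt\rho)$ is comparable to $(e^{\theta_s}-1)\La^{-1/2}|I_s|^{1/2}$. This norm depends continuously
on $\theta_s$ and does not depend on the other $\theta_t$. We can therefore choose $\theta_s\in[1,2N^4]$ so that it equals
$A\La^{-1/2}|v_s|$, where $A=e^{N^4}$. The normalized functions $\varphi_s=u_s/\|u_s\|$ have disjoint supports and satisfy
\begin{equation}\label{eq:phi}
\La^{1/2}A^{-1}\wt Y=\sum_s\varphi_sv_s+O(A^{-1}),\qquad|\varphi_s|+\La^{-1}|\varphi_s'|=O(|I_s|^{-1/2}).
\end{equation}
The same asymptotics shows that, for some $c=c(\rho,\varepsilon)>0$ and all large $n$, we have
$|\varphi_s|\ge c|I_s|^{-1/2}$ on $I_s$ outside a set of measure $\varepsilon|I_s|/(2\pi)$.

{\it The spectral projections.} Let $\wt\R$ be the resolvent of the string with density $\wt\rho$ at the point $\La^2$.
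Since $\wt Y_1(0)=\wt Y_2(\pi)=0$ and $[\wt Y',\wt Y]=1$, it exists. Its kernel with respect to $\wt\rho\,dx$ is
$\wt Y_1(\min(x,x'))\wt Y_2(\max(x,x'))$. Let $\Phi:\mathbb C^N\to L_2(\wt\rho)$ be the isometry taking the $s$-th
coordinate vector to $\varphi_s$. Comparing kernels by means of \eqref{eq:phi} and Proposition \ref{st:matrix}(a), we find
$$
\|\La A^{-2}\wt\R-\Phi\Gamma\Phi^*\|_{HS}=O\bigl(\sqrt N\,e^{N^3}A^{-1}\bigr)\le e^{-N^4/2}.
$$
Let $\gamma$ be an eigenvalue of $\Gamma$ and $\gamma'=\gamma+e^{-N^2}/2$. The circle with diameter $[\gamma',2]$ stays at
distance at least $e^{-N^2}/2$ from the spectrum of $\Phi\Gamma\Phi^*$. Integrating the resolvent identity over this circle,
we see that the spectral projection of $\La A^{-2}\wt\R$ for $(\gamma',\infty)$ differs from $\Phi\Pi_\gamma\Phi^*$ by at
most $e^{-N}$ in norm. This projection corresponds to the eigenvalues of the string in $(\La^2,\La^2+\La A^{-2}/\gamma')$.
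The $i$-th eigenvalue lies in $[i^2/2,2i^2]$, so the projection equals $S^{\wt\rho}_{i'}-S^{\wt\rho}_i$ with
$\La/2\le i\le i'\le2\La$.

Put $f_0=\Phi F$. As $F_s^2\le|I_s|$, \eqref{eq:phi} gives $f_0=O(1)$ and $f_0'=O(\La)$. There are only $N$ values of
$\gamma$. So, by Chebyshev's inequality, outside a set of measure $o(1)$
$$
\Osc_\La(\wt\rho,f_0)\ge\max_\gamma|\Phi\Pi_\gamma F|-1 .
$$
For $s\in G$ we have $|I_s|\le2\pi F_s^2$, and on $I_s$ the last maximum is at least $n|F_s\varphi_s|/2$. The intervals
with $s\notin G$ have total length $o(1)$. Hence $\Osc_\La(\wt\rho,f_0)\ge cn/6$ outside a set of measure
$\varepsilon/2+o(1)$. It remains to put $f=6f_0/(cn)$.
\end{proof}

We can now state the main results.

\begin{Theorem}\label{tm:upper}
There is an absolute constant $C$ such that for every operator $\L$, every $N\ge3$, all real $\la_1,\dots,\la_N$ and every
$f\in\bH$
\begin{equation}\label{eq:max}
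\Bigl\|\max_{1\le j\le N}|E_{\la_j}f|\Bigr\|\le C\,\frac{\ln N}{\ln\ln N}\,\|f\| .
\end{equation}
The order of growth in \eqref{eq:max} is exact, already for strings \eqref{eq:string}. If the spectrum of $\L$ is discrete,
then $\Omega$ is a Weyl multiplier for its system of eigenfunctions.
\end{Theorem}

\begin{Theorem}\label{tm:lower}
There exist a string \eqref{eq:string} and a continuous function $f$ with $f(0)=f(\pi)=0$ such that
$$
\limsup_{i\to\infty}|S_i^\rho f(x)|=\infty\qquad\text{for almost all }x\in[0,\pi].
$$
They can be chosen to satisfy either one of the following conditions.

{\rm(a)} The density $\rho$ belongs to $C^\alpha[0,\pi]$ for every $\alpha<1$, and $\sum|c_i(f)|^2W(i)<\infty$, where $W$
is any prescribed nonnegative sequence with $W(i)=o(\Omega(i))$.

{\rm(b)} $|\rho(x)-\rho(x')|\le\omega(|x-x'|)$, where $\omega$ is any prescribed modulus of continuity with
$\omega(h)/h\to\infty$ as $h\to0$.
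\end{Theorem}

\begin{Corollary}\label{cor:lip}
Let $\omega$ be a modulus of continuity. The sums $S_i^\rho f$ converge almost everywhere for all $f\in L_2$ and all strings
\eqref{eq:string} with $|\rho(x)-\rho(x')|\le\omega(|x-x'|)$ if and only if $\omega(h)=O(h)$.
\end{Corollary}

\begin{Corollary}\label{cor:dirac}
No sequence $o(\Omega(i))$ is a Weyl multiplier for all Dirac systems \eqref{eq:D} on $[0,\pi]$, even if $P=0$ and the
weight is uniformly positive and belongs to $C^\alpha$ for every $\alpha<1$.
\end{Corollary}

\begin{proof}[Proof of Theorem \ref{tm:upper}]
Let $\kappa\ge2$ be the least integer such that $\kappa^n>N$ for $n=\kappa^{12}$. Then $n\le C\ln N/\ln\ln N$. Choose a
measurable function $\la(x)\in\{\la_1,\dots,\la_N\}$ at which the maximum in \eqref{eq:max} is attained.

All intervals below are open on the left and closed on the right. Let $H_0$ contain all the $\la_j$. We obtain $\cH_k$ from
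$\cH_{k-1}$ in two steps. If $H^*\in\cH_{k-1}$ has $m$ of the points $\la_j$ in its interior, cut it at some of these points
into at most $\kappa$ pieces, each having at most $m/\kappa$ of them in its interior. Then bisect every piece. The
resulting partitions satisfy the hypotheses of Proposition \ref{st:square}. No $\la_j$ is interior to an interval of $\cH_n$,
so $\la(x)=b(H_n(x))$, where $b(H)$ denotes the right endpoint of $H$. Consequently
\begin{equation}\label{eq:tele}
E_{\la(x)}f(x)=E_{b(H_0)}f(x)-\sum_{k=1}^n\sum_{H\in\cH_k}\one_{X(H)}(x)\bigl(E_{b(H^*)}-E_{b(H)}\bigr)f(x).
\end{equation}

Let $H\in\cH_k$ be one half of the piece $(\alpha,\beta]\subset H^*=(\alpha^*,\beta^*]$, and let $H^\circ\in\cH_k$ be the
other half. Put $\sigma'_H=(\beta,\beta^*]$ if $H$ is the left half, and $\sigma'_H=(\alpha^*,\alpha]$ if it is the right
half. In both cases $\sigma'_H\subset\sigma_H$, and
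$$
E_{b(H^*)}-E_{b(H)}=\begin{cases}E(H^\circ)+E(\sigma'_H)&\text{for the left half},\\
E(H^*)-E(H)-E(H^\circ)-E(\sigma'_H)&\text{for the right half}.\end{cases}
$$
At a fixed level $k$, orthogonality shows that the terms with $E(H^*)$, those with $E(H)$ and those with $E(H^\circ)$ each
contribute to \eqref{eq:tele} a function of norm at most $\|f\|$. Over all levels this gives at most $3n\|f\|$.

We pair the sum of the remaining terms with a unit vector $g$. Each $H^*$ contains at most $2\kappa$ intervals $H$. So, by
Proposition \ref{st:square}, the modulus of the pairing is at most
$$
\sum_{k,H}\|E(\sigma'_H)f\|\,\|E(\sigma'_H)\one_{X(H)}g\|\le(2\kappa n)^{1/2}\|f\|\,(C\kappa^{11})^{1/2}\le Cn\|f\|.
$$
This proves \eqref{eq:max}. Its exactness follows from Proposition \ref{st:step} with $\rho=1$, $\varepsilon=1$ and the
least admissible $\La$. Indeed, there the maximal operator of the first $2\La$ partial sums has norm at least $cn$, while
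$\ln\La\asymp n\ln n$.

Finally, suppose that $\sum|c_i|^2\Omega(|i|)<\infty$. We treat positive indices; negative ones are treated in the same way.
Let $f_k$ be the sum of $c_iy_i$ over $2^{2^k}<i\le2^{2^{k+1}}$. Then $\sum(2^k/k)^2\|f_k\|^2<\infty$. Hence
$\sum\|f_k\|<\infty$, and $\sum f_k$ converges almost everywhere. Let $f_k^*$ be the maximum of the moduli of the partial
sums of $f_k$. By \eqref{eq:max}, $\sum\|f_k^*\|^2<\infty$, so $f_k^*\to0$ almost everywhere. Thus $\sum c_iy_i$ converges almost
everywhere.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tm:lower}]
For any string \eqref{eq:string} and any $g\in C_0^\infty(0,\pi)$ we have
\begin{equation}\label{eq:energy}
\sum i^2|c_i(g)|^2\le2\int_0^\pi|g'|^2 .
\end{equation}
Start with $\rho_0=1$, $g_0=0$, $\varepsilon_0=1$. At the $k$-th step apply Proposition \ref{st:step} to $\rho_{k-1}$ with
$\varepsilon=2^{-k}$. The parameters $n$ and $\La=\La_k$ are specified below. Let $\rho_k$ be the new density, let $f_k$ be
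the function obtained there multiplied by $k+2$, and put $g_k=g_{k-1}+f_k$.

By \eqref{eq:energy}, the norm of $\Osc_\La(\rho_k,g_{k-1})$ in $L_2(\rho_k)$ is at most
$\sum_{i>\La/2}|c_i(g_{k-1})|=O(\La^{-1/2})$. So, for large $n$, we have $\Osc_{\La_k}(\rho_k,g_k)\ge k+1$ outside a set
$\mathcal E_k$ of measure at most $2^{1-k}$. The eigenvalues of a string are simple, so each $S_i^\rho g$ depends
continuously on $\rho$ and $g$ in the uniform norm. Hence there is $\varepsilon_k\in(0,\varepsilon_{k-1})$ such that
$\Osc_{\La_k}(\rho,g)\ge k$ outside $\mathcal E_k$ whenever $|\rho-\rho_k|\le\varepsilon_k$ and $|g-g_k|\le\varepsilon_k$.

At each step we take $n$ so large that $|\rho_k-\rho_{k-1}|$ and $|f_k|$ do not exceed $2^{-k}\varepsilon_{k-1}$. Then
$\rho_k\to\rho$ and $g_k\to f$ uniformly, and $\Osc_{\La_k}(\rho,f)\ge k$ outside $\mathcal E_k$ for every $k$. By the
Borel--Cantelli lemma, the sums $S_i^\rho f$ are unbounded almost everywhere.

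It remains to secure (a) or (b). The increment of $\rho_k-\rho_{k-1}$ over a distance $h$ is at most
\begin{equation}\label{eq:incr}
N^{17}\min(h,2/\La).
\end{equation}
For (b), we fix $n$ and then take $\La$ so large that $N^{17}h\le2^{-k}\omega(h)$ for $h\le2/\La$. Then
\eqref{eq:incr} is at most $2^{-k}\omega(h)$ for all $h$.

For (a), we take an admissible $\La\in[N^{20k},2N^{20k}]$. Then \eqref{eq:incr} is at most
$2N^{-3}h^{1-1/k}\le2^{-k}h^{1-1/k}$ for large $n$. So $\rho\in C^\alpha$ for every $\alpha<1$. Put
$W^*(t)=\max_{i\le t}W(i)$; then $W^*(t)=o(\Omega(t))$. Split the following sum at $i=\La^2$, and use Bessel's inequality,
\eqref{eq:energy} and $W(i)=O(i)$. For every string \eqref{eq:string}, and in particular for the limiting one, we obtain
$$
\sum_iW(i)|c_i(f_k)|^2\le C_kn^{-2}\bigl(W^*(\La^2)+1\bigr),
$$
where $C_k$ does not depend on $n$ or on the string. Since $\ln\La\asymp kn\ln n$, we have $\Omega(\La^2)=O(k^2n^2)$. The
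right-hand side therefore tends to zero as $n\to\infty$, and we can make it less than $4^{-k}$. The triangle inequality
now gives $\sum W(i)|c_i(f)|^2\le1$.
\end{proof}

\begin{proof}[Proof of the corollaries]
Consider the system \eqref{eq:D} with $P=0$, weight $\diag(\rho,1)$, and first component vanishing at $0$ and $\pi$. If
$k_i^2$ are the eigenvalues of the string \eqref{eq:string}, then the eigenvalues of this system are $0$ and $\pm k_i$. Its
eigenfunctions are proportional to $(0,1)^\top$ and $(y_i,\pm y_i'/k_i)^\top$. The vector function $(f,0)^\top$ has
coefficients $c_i(f)/\sqrt2$ and symmetric partial sums $(S_i^\rho f,0)^\top$. So Corollary \ref{cor:dirac} follows from
Theorem \ref{tm:lower}(a).

Since $\omega$ is subadditive, $\omega(h)/h$ has a finite or infinite limit as $h\to0$. The necessity in Corollary
\ref{cor:lip} thus follows from Theorem \ref{tm:lower}(b).

Conversely, let $\rho$ be Lipschitz. Multiplying it by a constant, we may assume that $t=\int_0^x\sqrt\rho$ runs over
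$[0,\pi]$. Denote the components of a solution of the above system by $u,v$, and put
$\y=(\rho^{1/4}u-i\rho^{-1/4}v,\ \rho^{1/4}u+i\rho^{-1/4}v)^\top$. The system becomes
$$
\begin{pmatrix}-i&0\\0&i\end{pmatrix}\frac{d\y}{dt}+\begin{pmatrix}0&ir\\-ir&0\end{pmatrix}\y=\la\y,\qquad
r=\frac14\frac{d\ln\rho}{dt}\in L_\infty .
$$
The boundary conditions say that the sum of the components of $\y$ vanishes at both ends, and they are Birkhoff regular.
Apply Theorem \ref{tm:Sad} with $\varkappa=\mu=2$, $\nu=\infty$ to the vector function $\rho^{1/4}f\cdot(1,1)^\top$. Its
symmetric partial sums are $\rho^{1/4}S_i^\rho f\cdot(1,1)^\top$. For the unperturbed operator they are the partial sums of a
sine series, and these converge almost everywhere by Theorem \ref{tm:Car}. Each symmetric sum differs from one of the sums
in Theorem \ref{tm:Sad} by a bounded number of terms. The terms of an orthogonal series with square summable coefficients
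tend to zero almost everywhere. Hence $S_i^\rho f$ converges almost everywhere.
\end{proof}

For the density of Theorem \ref{tm:lower}(a), the last substitution defines a Dirac operator whose potential is the
distributional derivative of a function belonging to every $C^\alpha$, $\alpha<1$. For this operator and a suitable
continuous function, the difference between the perturbed and unperturbed partial sums is unbounded almost everywhere.
Thus the uniform equiconvergence in Theorem \ref{tm:Sad} does not survive an arbitrarily small negative order of
smoothness of the potential.

\end{document}
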